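\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PSL}{PSL}

\title[Subfactors of $\LL T$ and $C^\ast$-simplicity]{Full subfactors of the Thompson group factor $\LL T$, and a finitely presented simple group that is not $C^\ast$-simple}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every full subfactor of the von Neumann algebra $\LL T$ of the Thompson group $T$ has atomic relative commutant, even asymptotically. Hence a II$_1$ subfactor of $\LL T$ is either full and prime, or has only subfactors with property $\Gamma$. Moreover, no amplification of $\LL V$ embeds into $\LL T$, so these two factors are not isomorphic. We also construct a finitely presented simple group whose reduced $C^\ast$-algebra has a unique tracial state but is not simple.
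\end{abstract}

\maketitle

\section{Introduction}

The Thompson groups $F\subseteq T\subseteq V$ give rise to II$_1$ factors $\LL F\subseteq\LL T\subseteq\LL V$. Jolissaint \cite{Jol} showed that $\LL F$ is McDuff. Haagerup and Olesen \cite{HO} showed that $T$ and $V$ are not inner amenable, so that $\LL T$ and $\LL V$ are \emph{full}, meaning that they lack property $\Gamma$. A primeness theorem for both factors appears in \cite{DSK}. These results treat $T$ and $V$ alike.

Our first result concerns arbitrary subfactors, and it separates the two groups. If $N\subseteq\LL T$ is a full subfactor, then every bounded weakly null sequence in $\LL T$ that asymptotically commutes with $N$ tends to zero in $2$-norm (Theorem \ref{main}). Thus every subfactor of $\LL T$ that contains a full subfactor is itself full and prime. Since $\LL T$ contains the full factor of $\PSL(2,\mathbb Z)$, this includes the fullness and primeness of $\LL T$. It also follows that the chain $\LL F\subseteq\LL T\subseteq\LL V$ is strictly increasing for embeddability up to amplification.

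Our second result concerns $C^\ast$-simplicity, that is, simplicity of the reduced group $C^\ast$-algebra. De la Harpe \cite{dlH} asked whether it is equivalent to uniqueness of the trace. The trace is unique exactly when the amenable radical is trivial \cite{BKKO}, and Le Boudec \cite{LB} answered the question in the negative. Some of his groups are finitely generated and simple, but to our knowledge no finitely presented counterexample was known. The natural candidate was $T$, which fails to be $C^\ast$-simple exactly when $F$ is amenable \cite{HO,LBMB}. The recent proof by OpenAI \cite{OAI} that $F$ is non-amenable rules this candidate out. We construct finitely presented simple counterexamples (Theorem \ref{fp}).

Neither proof uses \cite{OAI}. The first occupies Sections \ref{s:rel}--\ref{s:main}. It begins with Popa's spectral gap argument \cite{Pop} for Farley's cocycle \cite{Far}, and is then modelled on the argument of Brin and Squier \cite{BS}, in which supports are moved off themselves. Section \ref{s:fp} is independent of the rest. We do not decide whether the subfactors with property $\Gamma$ are McDuff, or whether the full ones contain free group factors.

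We close by fixing a model for the groups; see \cite{CFP}. A \emph{cylinder of level} $\ell\ge1$ in $\cC=\{0,1\}^{\mathbb N}$ is the set of sequences with a given prefix of length $\ell$. A map is \emph{affine} on a cylinder if it acts there by replacing the prefix. The group $V$ consists of the homeomorphisms of $\cC$ that are affine on all cylinders of large level. Its subgroups $F$ and $T$ preserve the lexicographic order and the associated cyclic order, respectively. The eventually zero sequences form a $T$-orbit $D\cong T/F$. An \emph{arc} is a proper clopen cyclic interval; its first point lies in $D$. For a cylinder $I$, let $c_I\colon\cC\to I$ be the map that adds the prefix. A \emph{chart} is a map $g\circ c_I$ with $g\in T$. The stabilizer of a chart fixes its image pointwise.

Throughout, $M=\LL T$, with trace $\tau$ and canonical unitaries $u_g$. Subfactors are unital and of type II$_1$.

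\section{Commuting sequences and relative amenability}\label{s:rel}

In this section we reduce the first result to a question about relative amenability. Following \cite{OP}, a subalgebra $N\subseteq M$ is \emph{amenable relative to} $\LL F$ if $\tau$ extends to an $N$-central state on $\cM_0=\ell^\infty(D)\rtimes T$.

\begin{proposition}\label{reduce}
Let $N\subseteq M$ be a full subfactor. Suppose that a bounded weakly null sequence $(x_n)$ in $M$ asymptotically commutes with $N$, and that $\inf_n\|x_n\|_2>0$. Then some full subfactor of $M$ is amenable relative to $\LL F$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the set of charts and $\mathcal S$ the set of all $c_I$. Then $\kappa(g)=1_{g\mathcal S}-1_{\mathcal S}$ is a cocycle with values in $\ell^2(\mathcal H)$. It is proper: if $g$ fails to be affine on at most $r$ cylinders, then it is affine on every cylinder of level $r+1$, and only finitely many $g$ have this property.

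Give $X=\mathbb R^{\mathcal H}$ the Gaussian product measure, and view $\kappa(g)$ as a linear function on $X$. The formula $\alpha_s(u_g)=e^{is\kappa(g)}u_g$ defines trace preserving embeddings of $M$ into $L^\infty(X)\rtimes T$. They converge pointwise to the inclusion as $s\to0$, and $E_M\alpha_s$ is compact on $L^2(M)$ for $s>0$. So we can choose $s_j\to0$ and $n_j\to\infty$ such that the elements $\xi_j=(1-E_M)\alpha_{s_j}(x_{n_j})$ have $2$-norms bounded below. They are uniformly bounded and asymptotically commute with $N$.

The space $L^2(X)\ominus\mathbb C$ is an orthogonal sum of subspaces $H_A$, indexed by the non-empty finite sets $A\subseteq\mathcal H$ and permuted accordingly by $T$. Let $\nu_A$ be the distribution of the first point of the image of a uniformly chosen chart in $A$. The maps $\eta\mapsto\nu_A^{1/2}\otimes\eta$ on $H_A$ define an equivariant isometry into $\ell^2(D)\otimes(L^2(X)\ominus\mathbb C)$. Compression by it gives a unital completely positive $M$-bimodular map
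\[
\Psi\colon\cM_0\to B\big((L^2(X)\ominus\mathbb C)\otimes\ell^2(T)\big)
\]
whose range commutes with the right action of $M$. A cluster point of the functionals $\langle\Psi(\cdot)\xi_j,\xi_j\rangle$ is $N$-central, and its restriction to $M$ is non-zero and dominated by a multiple of $\tau$. The density of this restriction lies in $N'\cap M$. Conjugating by a function of the density, we get an $N$-central positive functional $\varphi$ with $\varphi|_M=\tau(\cdot\,e)$, for a non-zero projection $e\in N'\cap M$.

Choose a projection $p\in N$ such that $1/\tau(pe)$ is an integer, and matrix units $(v_{ij})$ in $M$ with $v_{11}=pe$ and $\sum_iv_{ii}=1$. The subfactor generated by $pNpe$ and the $v_{ij}$ is an amplification of $N$, so it is full. The state $\sum_i\varphi(v_{1i}\cdot v_{i1})$ extends $\tau$ and is central for this subfactor.
\end{proof}

Put $Z=D\times(0,\infty)$, with the product of counting measure and Lebesgue measure, and with $T$ acting on the first coordinate. Let $\cM=L^\infty(Z)\rtimes T\supseteq M$, with its canonical trace $\Tr$. We call a projection $P\in\cM$ \emph{subtracial} if $\Tr(Py)\le\tau(y)$ for all $y\in M_+$.

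\begin{lemma}\label{proj}
Let $N$ be amenable relative to $\LL F$, and let $t\in N'\cap M$ be self-adjoint. There are subtracial projections $P_r$ such that $\Tr(P_r)\to1$ and $\|[P_r,y]\|_2\to0$ for all $y\in N\vee W^\ast(t)$.
\end{lemma}

\begin{proof}
Averaging over the group $\{e^{ist}\}$, we may assume that the state is also invariant under conjugation by this group. Day's convexity argument gives positive unit vectors $\mu_r\in L^1(\cM_0)$ that asymptotically commute with a countable set of unitaries generating $N\vee W^\ast(t)$, and whose restrictions to $M$ have densities $d_r\to1$ in $L^1(M)$. Conjugating $\mu_r$ by $\max(d_r,1)^{-1/2}$ changes it by $o(1)$ and makes $d_r\le1$.

Let $P_r$ be the field of projections $s\mapsto1_{(s,\infty)}(\mu_r)$. Then $\Tr(P_ry)=\tau(d_ry)$ for $y\in M$. By the Powers--St{\o}rmer inequality and \cite[Lemma 1.2.6]{Con}, the $P_r$ asymptotically commute with the chosen unitaries. This extends to $N\vee W^\ast(t)$, since $\|P_ry\|_2$ and $\|yP_r\|_2$ are at most $\|y\|_2$.
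\end{proof}

\section{Spectral gap and disjoint supports}\label{s:gap}

In this section and the next, $N\subseteq M$ is a full subfactor that is amenable relative to $\LL F$. We first recall what fullness gives; see \cite[Theorems 2.1 and 5.1]{Con} and \cite[Lemma 2.2]{Haa}.

\begin{theorem}[Connes]
A full factor $N$ contains unitaries $a_1,\dots,a_q$ such that, for some $\rho<1$, the map $\Theta(y)=\frac1q\sum_ia_iya_i^\ast$ has norm at most $\rho$ on $L^2(N)\ominus\mathbb C$, and $\|\frac1q\sum_ia_i\otimes\bar a_i\|_{\min}\le\rho$.
\end{theorem}

We may assume that half of the $a_i$ equal $1$ and that the others come in adjoint pairs. Shrinking $N$, we also assume that they generate $N$. Then $\Theta$ is a positive contraction on $L^2(M)$, and $\Theta^n\to E_Q$ strongly, where $Q=N'\cap M$. For a word $v=i_1\cdots i_n$ we write $a_v=a_{i_1}\cdots a_{i_n}$, and similarly for other lists. Let $b_1,\dots,b_q\in\mathbb C[T]$ be contractions with the same pattern of ones and adjoint pairs. They will be specified in Section \ref{s:main}.

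A \emph{system of supports with $k$ arcs} is a countable $T$-set $W$ together with sets $K_w\subseteq\cC$, each a union of at most $k$ arcs, such that $K_{gw}=gK_w$ and the stabilizer $T_w$ acts trivially outside $K_w$. Fix such a system.

We regard elements of $\ell^2(W)\otimes L^2(M)$ and $\ell^2(W)\otimes L^2(\cM)$ as columns $\xi=(\xi_w)$. A column is \emph{finite} if it has finitely many non-zero entries, all bounded. The formula $\Delta(u_g)\xi=(u_g\xi_{g^{-1}w})_w$ defines a representation of $M$. Put
\[
S\xi=\frac1q\sum_i\Delta(b_i)\,\xi\,a_i^\ast .
\]
Then $0\le S\le1$. Moreover, $S$ preserves finite columns and does not increase their operator norm. Fix $\rho^{1/4}<\lambda_0<\lambda_1<1$ and a smooth function $f\colon\mathbb R\to[0,1]$ that vanishes below $\lambda_0$ and equals $1$ above $\lambda_1$.

For $z\in Z$, let $z_0\in D$ be its first coordinate, and let $<_z$ be the linear order on $\cC$ obtained by starting the cyclic order at $z_0$. The entries of a matrix over $\cM$ have Fourier expansions $\sum_g\phi_gu_g$, where the $\phi_g$ are functions on $Z$. Thus a matrix indexed by $W$ has a scalar coefficient at each quadruple $(w,w',g,z)$. We call the quadruple \emph{separated} if $K_w$, $gK_{w'}$ and $\{z_0\}$ are pairwise disjoint. Let $\Pi$ be the multiplier that keeps only the separated coefficients.

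The next lemma is M. Riesz's argument for the Hilbert transform; compare \cite{Ran,GPX}.

\begin{lemma}\label{riesz}
For even $p$, the map $\Pi$ has norm at most $(6p)^{k^2}$ on finite matrices over $L^p(\cM)$.
\end{lemma}

\begin{proof}
Label the rows by points $x_i\in\cC$ and the columns by points $y_j\in\cC$. We claim that the multipliers $1[x_i<_zgy_j]$ and $1[x_i\le_zgy_j]$ have norm at most $2p$. By density, consider a matrix $A$ with finitely many non-zero Fourier coefficients, each bounded and supported on a set of finite measure. Put $X=\left(\begin{smallmatrix}0&A\\A^\ast&0\end{smallmatrix}\right)$, and break ties between row labels and column labels consistently, in one of the two possible ways. Then $X=X_++X_+^\ast$, where $X_+$ consists of the coefficients at which the first label precedes the $g$-translate of the second.

This relation is transitive under multiplication, so $\Tr(X_+^p)=0$. Write $2X_+=X+iH$ with $H$ self-adjoint. Expanding $(X+iH)^p$ and using H\"older's inequality gives $2\|H\|_p^p\le(\|X\|_p+\|H\|_p)^p$. Hence $\|H\|_p\le p\|X\|_p/\log2$, and the claim follows.

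The conditions $z_0\notin K_w$ and $z_0\notin gK_{w'}$ are imposed by multiplying on the left and on the right by diagonal projections. When they hold, all arcs are intervals for $<_z$. The indicator that the $i$th arc of $K_w$ and the $j$th arc of $gK_{w'}$ are disjoint is then a sum of two comparisons of endpoints. Using diagonal projections to allow for missing arcs, it defines a multiplier of norm at most $4p+3\le6p$. Take the product over $i,j\le k$.
\end{proof}

The following is the only place where the spectral gap is used.

\begin{lemma}\label{vanish}
Let $x$ be a finite column over $M$, let $P$ be subtracial, and put $\eta=f(S)(xP)$. For every unitary $e\in N$, all separated coefficients of $\eta e\eta^\ast$ vanish.
\end{lemma}

\begin{proof}
Fix $w,w',g$ with $K_w\cap gK_{w'}=\emptyset$, and $\phi\in L^\infty(Z)$ supported where $z_0\notin K_w\cup gK_{w'}$. Put $\xi=xP$ and
\[
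c(n,n')=\Tr\big(u_g^\ast\phi\,(S^n\xi)_w\,e\,(S^{n'}\xi)_{w'}^\ast\big).
\]
Let $v$ be a uniformly random word of length $n$, and let $v',v''$ be independent ones of length $n'$. Each non-zero entry $\xi_y$ with $g_0y=w$, for some $g_0\in T$, contributes $\EE\,q_vu_{g_0}\xi_ya_v^\ast$ to $(S^n\xi)_w$. Here $q_v=E_{\LL T_w}(b_vu_{g_0}^\ast)$ is a contraction. So $c(n,n')$ is a sum of boundedly many terms
\[
\EE\Tr\big(u_g^\ast\,p_{v'}\phi\,q_v\,\zeta_1\,a_v^\ast ea_{v'}\,\zeta_2^\ast\big),
\]
with fixed $\zeta_1,\zeta_2\in MP$ and contractions $q_v\in\LL T_w$ and $p_{v'}\in\LL T_{gw'}$.

By disjointness of supports, $p_{v'}$, $\phi$ and $q_v$ commute. The term therefore equals $\EE\Tr(\beta_v\alpha_{v'}a_v^\ast ea_{v'})$, where $\beta_v=\zeta_2^\ast u_g^\ast\phi q_v$ and $\alpha_{v'}=p_{v'}\zeta_1$. By the Cauchy--Schwarz inequality in $v$, its squared modulus is at most a constant times
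\[
\EE_v\big\|\EE_{v'}\,\alpha_{v'}a_v^\ast ea_{v'}\big\|_2^2
=\EE\Tr\big(\alpha_{v''}^\ast\alpha_{v'}\,\Theta^n(ea_{v'}a_{v''}^\ast e^\ast)\big).
\]
Since $\alpha_{v'}=\alpha_{v'}P$ and $P$ is subtracial, this is at most a constant times
\[
\EE\|\Theta^n(ea_{v'}a_{v''}^\ast e^\ast)\|_2\le\rho^n+\EE|\tau(a_{v'}a_{v''}^\ast)|\le\rho^n+\rho^{n'} .
\]
The last step uses $\EE|\tau(a_{v'}a_{v''}^\ast)|^2\le\|\frac1q\sum_ia_i\otimes\bar a_i\|^{2n'}$. Thus $c(n,n')=O(\rho^{n/2}+\rho^{n'/2})$.

Replacing $S^n$ and $S^{n'}$ in $c(n,n')$ by smooth functions of $S$ defines a distribution $\sigma$ on $\mathbb R^2$, supported in $[0,1]^2$, with moments $c(n,n')$. For any polynomial $r$ in two variables, the push-forward of $r\sigma$ under $(s,t)\mapsto st$ has moments $O(\rho^{n/2})$. By the Paley--Wiener--Schwartz theorem, it is supported in $[-\rho^{1/2},\rho^{1/2}]$. As polynomials are dense in $C^\infty$, the distribution $\sigma$ vanishes where $st>\rho^{1/2}$. Since $\lambda_0^2>\rho^{1/2}$, we obtain $\sigma(f\otimes f)=0$, as required.
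\end{proof}

The column $\eta$ need not be bounded, so we pass to polynomial approximations. Let $f_j$ be the $j$th partial sum of the Chebyshev series of $f$ on $[-1,1]$.

\begin{proposition}\label{tail}
For every finite column $x$ over $M$ there are numbers $\varepsilon_j\to0$ with the following property. Let $P$ be subtracial, let $e\in N$ be unitary, and put $\eta_j=f_j(S)(xP)$. If $Y$ is a finite matrix over $\cM$ with $\|Y\|_2,\|Y\|\le1$, then $|\langle\eta_je\eta_j^\ast,\Pi Y\rangle|\le\varepsilon_j$.
\end{proposition}

\begin{proof}
The Chebyshev coefficients $\gamma_i$ of $f$ decay faster than any power of $i$. The $i$th Chebyshev polynomial is bounded by $1$ on $[-1,1]$, and the absolute values of its coefficients sum to at most $3^i$. Hence $f(S)(xP)=\sum_i\theta_i$, where $\|\theta_i\|_2\le|\gamma_i|\|x\|$ and $\|\theta_i\|\le3^i|\gamma_i|\|x\|$.

Let $p=2\max(i,l,1)$, with conjugate exponent $p'$. Interpolation gives $\|\theta_i\|_{2p'}\le3|\gamma_i|\|x\|$, and likewise for $l$. By Lemma \ref{riesz},
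\[
|\langle\theta_ie\theta_l^\ast,\Pi Y\rangle|\le9\|x\|^2|\gamma_i\gamma_l|\,(6p)^{k^2},
\]
and the right-hand side is summable over $(i,l)$. Suppose that $Y$ has finitely many non-zero Fourier coefficients, each bounded with support of finite measure. Then $\sum_{i,l}\langle\theta_ie\theta_l^\ast,\Pi Y\rangle=0$ by Lemma \ref{vanish}. Kaplansky's density theorem and dominated convergence extend this identity to all $Y$. So we may take for $\varepsilon_j$ the sum of the bounds over $\max(i,l)>j$.
\end{proof}

\section{Invariant points}\label{s:points}

In this section we show that the supports must contain points that are fixed by $N$, in the following sense. An \emph{invariant $m$-tuple} is a unital positive map $\Phi\colon C(\cC^m)\to B(L^2(M))$ that is equivariant for the left action of $T$, and whose range commutes with right multiplication by $N$. We write $\Phi(K)$ for $\Phi(1_K)$. The probability measure $K\mapsto\langle\Phi(K)1,1\rangle$ is the \emph{law} of $\Phi$. An \emph{invariant point} is an invariant $1$-tuple. For projections as in Lemma \ref{proj}, a limit along an ultrafilter
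\begin{equation}\label{base}
\langle\Phi_1(\phi)y,y'\rangle=\lim_r\Tr\big(\phi(z_0)\,yP_ry'^\ast\big)
\end{equation}
defines an invariant point.

Put $\varepsilon_0=(1-\lambda_1)/20$. This number does not depend on the $b_i$, on $W$ or on $k$.

\begin{proposition}\label{key}
Let $\xi\in\ell^2(W)\otimes L^2(M)$ be a unit vector with $\|\Delta(b_i)\xi-\xi a_i\|_2\le\varepsilon_0$ for all $i$. Then there is an invariant point $\Xi$ such that
\[
\sum_w\langle\Xi(K_w)\xi_w,\xi_w\rangle\ge\frac1{3(k+1)} .
\]
\end{proposition}

\begin{proof}
By approximation, it suffices to obtain the bound $2/(5k+5)$ for a finite unit column $\zeta$ with $\|\zeta-S\zeta\|_2\le2\varepsilon_0$. Note that $\|\zeta-f(S)\zeta\|_2\le1/10$. Put
\[
t=E_Q(\zeta^\ast\zeta),\qquad c=(t+\tfrac1{10})^{-1/4},\qquad x=\zeta c .
\]
Then $E_Q(x^\ast x)=tc^2$, $tc^4\le1$ and $\tau(t^2c^4)\ge9/10$.

Take $P=P_r$ from Lemma \ref{proj}. Since $P\cM P$ is finite, it contains unitaries $a_i'$, in the same pattern as the $a_i$, with $\|a_i'-a_iP\|_2\to0$. Let $\EE$ denote the average over words $v$ whose length is uniform in $\{0,\dots,n-1\}$ and whose letters are independent and uniform. Let $\lim$ stand for $\lim_n\lim_r$, taken along free ultrafilters.

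For a finite column $y$ over $M$, the $L^1$-distance from $\EE\,a_v'y^\ast ya_v'^\ast$ to $PE_Q(y^\ast y)P$ has limit zero. Hence, for uniformly bounded positive $A\in\cM$ not depending on $v$,
\begin{equation}\label{mix}
\lim\EE\Tr(A\,a_v'x^\ast xa_v'^\ast)=\lim\Tr(A\,t^{1/2}cPct^{1/2}).
\end{equation}
For fixed $A\in M$ this equals $\tau(Atc^2)$. If $x$ is replaced on the left by a column $y$ with $E_Q(y^\ast y)\le Ctc^2$, then the left-hand side is at most $C$ times the right-hand side.

\smallskip\noindent\emph{Step 1: most coefficients are not separated.}
Put $Y_v=xa_v'x^\ast$. By \eqref{mix}, $\lim\EE\|Y_v\|_2^2=\tau(t^2c^4)\ge9/10$. Let $\delta^2=\lim\EE\|\Pi Y_v\|_2^2$ and $x_j=f_j(S)x$. Since $S$ commutes with right multiplication by $Q$, we have
\[
x_j=(f_j(S)\zeta)c,\qquad E_Q(x_j^\ast x_j)\le\|f_j\|_\infty^2\,tc^2 .
\]
Now $Y_v-x_ja_v'x_j^\ast=(x-x_j)a_v'x^\ast+x_ja_v'(x-x_j)^\ast$. Apply \eqref{mix} to the first term and to the adjoint of the second, and use $tc^4\le1$. This gives
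\[
\lim\big(\EE\|Y_v-x_ja_v'x_j^\ast\|_2^2\big)^{1/2}\le(1+\|f_j\|_\infty)\|\zeta-f_j(S)\zeta\|_2=:\delta_j .
\]
For fixed $j$ and $v$, the $L^2$-distance between $x_ja_v'x_j^\ast$ and $\eta_ja_v\eta_j^\ast$ tends to zero as $r\to\infty$. Pairing with $\Pi Y_v$ and using Proposition \ref{tail}, we get $\delta^2\le\delta\delta_j+\|x\|^2\varepsilon_j$. Letting $j\to\infty$ gives $\delta\le1/5$. Hence
\begin{equation}\label{bad}
\lim\EE\|(1-\Pi)Y_v\|_2^2\ge4/5 .
\end{equation}

\smallskip\noindent\emph{Step 2: two positive maps.}
Let $\cM_2=L^\infty(Z\times D)\rtimes T\supseteq\cM$, with trace $\Tr_2$. We write points of $Z\times D$ as $(z,\omega)$. For $s\in D$, let $p_s$, $k_s$ and $k_s^+$ be the indicators of $\omega=s$, $s<_z\omega$ and $s\le_z\omega$. Define
\[
m=\EE\sum_{w,s}a_v'x_w^\ast\,p_s\,x_wa_v'^\ast ,
\]
where $s$ runs over the first points of the arcs of $K_w$. Define $h$, $h^+$ and $\sigma$ in the same way, with $p_s$ replaced by $k_s$, $k_s^+$ and $1$. For $\phi\in C(\cC)$ and $y,y'\in M$, put
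\[
\langle\Xi_1(\phi)y,y'\rangle=\lim\Tr_2\big(\phi(\omega)\,yc\,m\,cy'^\ast\big).
\]
This is a positive equivariant map, and $\Xi_1(1)\le k$ by \eqref{mix}. Let $\Xi_2=R\Phi_1(\cdot)R$, where $R$ is right multiplication by $t^{1/2}c^2$. Then $\Xi_2(1)\le1$.

If $(w,w',g,z)$ is not separated, then one of the following holds:
\begin{itemize}
\item $z_0\in K_w$;
\item $gs\in K_w$ for the first point $s$ of some arc of $K_{w'}$;
\item one of these two conditions holds for the adjoint quadruple $(w',w,g^{-1},g^{-1}z)$.
\end{itemize}
The matrices $Y_v$ and $Y_v^\ast$ have the same distribution. So \eqref{mix} and \eqref{bad} give
\[
\tfrac45\le2\sum_w\big\langle(\Xi_1+\Xi_2)(K_w)\zeta_w,\zeta_w\big\rangle .
\]
We show below that $\Xi_1$ commutes with right multiplication by $N$. Granting this, put $\Xi'=(\Xi_1+\Xi_2)/(k+1)$ and $\beta=1-\Xi'(1)$. Then $\Xi=\Xi'+\beta^{1/2}\Phi_1(\cdot)\beta^{1/2}$ is the required invariant point.

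\smallskip\noindent\emph{Step 3: invariance of $\Xi_1$.}
This is an operator version of the fact that a stationary probability measure for a symmetric random walk on the line is invariant; see \cite{DKNP}. All estimates below are uniform in $r$.

Write $X^i=a_i'Xa_i'^\ast$ and $\Theta'(X)=\frac1q\sum_iX^i$. The elements $m,h,h^+,\sigma$ are Ces\`aro means for $\Theta'$. Hence $\|\Theta'm-m\|_1$ and $\|\Theta'h-h\|$ are $O(1/n)$, while $\|m\|_1$ and $\|h\|$ are bounded. As $\Theta'$ is symmetric,
\[
\frac1q\sum_i\Tr_2\big(m(h-h^i)^2\big)=\Tr_2\big((\Theta'm-m)h^2\big)+O(1/n)=O(1/n).
\]
Fix $i$, and put $d=h-h^i$ and $d^+=h^+-(h^+)^i$. The estimate above, also applied to the index of $a_i^\ast$, gives $\Tr_2((m+m^i)d^2)=O(1/n)$. The same holds for $d^+$. In the same way, $\|\sigma-\sigma^i\|_2^2=O(1/n)$ in $L^2(\cM)$.

For $s\in D$, let $l_s$ be the indicator of $\omega<_zs$. We claim that
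\begin{equation}\label{tele}
\|p_sd\|_2^2=\operatorname{Re}\Tr_2\big(l_s(m-m^i)(d+d^+)\big).
\end{equation}
The operators $m$ and $m^i$ are finite sums of terms $yp_{s'}y^\ast$ with $y\in\cM\cap L^2(\cM)$, and $h,h^i$ are the corresponding sums of terms $yk_{s'}y^\ast$. Each Fourier coefficient of $d$ at $(z,\omega)$ is the sum, over $\omega'<_z\omega$, of the same coefficient of $m-m^i$ at $(z,\omega')$. For $d^+$ the sum is over $\omega'\le_z\omega$. If the $y$'s have finite Fourier expansions, these sums are finite, and \eqref{tele} follows by telescoping. The general case follows by bounded $\ast$-strong and $L^2$ approximation of the $y$'s.

By the Cauchy--Schwarz inequality, \eqref{tele} gives $\|p_sd\|_2^2=O(n^{-1/2})$, uniformly in $s$. Comparing Fourier coefficients, and using $d=dP$, we get for $g,g'\in T$
\[
\big|\Tr_2\big(l_su_g(m-m^i)u_{g'}^\ast\big)\big|=\big|\Tr_2(p_su_gd\,u_{g'}^\ast)\big|\le\|p_{g^{-1}s}d\|_2=O(n^{-1/4}).
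\]
The indicator of the arc from $s$ up to, but not including, $s'$ is $l_{s'}-l_s+1[s'<_zs]$. The last term depends only on $z$, so its contribution is at most $\|\sigma-\sigma^i\|_2$. Finally, $\|m^i-a_ima_i^\ast\|_1\to0$ as $r\to\infty$, because $\sigma$ is bounded. Hence
\[
\lim\Tr_2\big(\phi\,y(m-a_ima_i^\ast)y'^\ast\big)=0
\]
when $\phi$ is the indicator of an arc and $y,y'\in\mathbb C[T]$. By continuity this holds for all $\phi\in C(\cC)$ and $y,y'\in M$. Since $c$ commutes with the $a_i$, the proof is complete.
\end{proof}

\section{Full subfactors of $\LL T$}\label{s:main}

We now prove the first result. The idea is to collect nearly all invariant points and then to cut them out of the supports, which contradicts Proposition \ref{key}.

\begin{theorem}\label{main}
Let $N\subseteq\LL T$ be a full subfactor. Every bounded weakly null sequence in $\LL T$ that asymptotically commutes with $N$ tends to zero in $2$-norm. In particular, $N'\cap\LL T$ is atomic.
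\end{theorem}

\begin{proof}
Suppose not. By Proposition \ref{reduce} we may assume that $N$ is amenable relative to $\LL F$, so that Sections \ref{s:gap} and \ref{s:points} apply.

For an invariant tuple $\Phi$, let $\nu_\ell(\Phi)$ be the expected number, under its law, of cylinders of level $\ell$ that contain some coordinate. Put $\nu(\Phi)=\sum_\ell4^{-\ell}\nu_\ell(\Phi)\le1$. An \emph{extension} of an invariant $m$-tuple $\Phi$ is an invariant $(m+1)$-tuple $\Phi'$ with $\Phi'(\phi\otimes1)=\Phi(\phi)$. Extensions exist, since we may repeat a coordinate, and they do not decrease any $\nu_\ell$. Starting from \eqref{base}, choose $\Phi_{m+1}$ among the extensions of $\Phi_m$ so that $\nu(\Phi_{m+1})$ is within $1/m$ of the supremum. Since $\nu(\Phi_m)$ converges, for every $\ell$ we have
\begin{equation}\label{greedy}
\sup\{\nu_\ell(\Phi')-\nu_\ell(\Phi_m):\Phi'\text{ extends }\Phi_m\}\to0\qquad(m\to\infty).
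\end{equation}

By Kaplansky's theorem, choose the $b_i$ with $\|a_i-b_i\|_2\le\varepsilon_0/2$, and let $\Sigma\subseteq T$ be the union of their supports. Choose $\ell$ such that each $g\in\Sigma$ is affine on all cylinders of level at least $\ell$, and changes their levels by at most $\ell$. Let $\delta>0$ satisfy $2\sqrt{3\delta}\sum_g|\hat b_i(g)|\le\varepsilon_0/2$ for all $i$. Fix $m$ with $\nu_\ell(\Phi_{m'})-\nu_\ell(\Phi_m)\le\delta$ for all $m'\ge m$, and fix $L\ge\ell$ with $2\ell m/L\le\delta$. Now let $m'\ge m$ be arbitrary, put $\Phi=\Phi_{m'}$, and let $L'\ge2L$ satisfy $2\ell m'/L'\le\delta$.

Consider pairs $(n,J)$, where $n\in[L,2L)^m$ is an integer vector and $J=J_1\times\dots\times J_{m'}$ is a product of cylinders with levels in $[L',2L')$. Pick $(\omega_1,\dots,\omega_{m'})\in J$, and define cylinders $I_j$ as follows.
\begin{itemize}
\item For $j\le m$, let $I_j$ be the cylinder of level $n_j$ containing $\omega_j$.
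\item If $j>m$ and $\omega_j\in I_i$ for some $i\le m$, put $I_j=I_i$ for the least such $i$.
\item Otherwise, let $I_j$ be the largest cylinder that contains $\omega_j$ and none of $\omega_1,\dots,\omega_m$.
\end{itemize}
The $I_j$ depend only on $(n,J)$, contain the $J_j$, and have level less than $2L$. Let $w(n,J)$ be the tuple of charts $(c_{I_1},\dots,c_{I_{m'}},c_{J_1},\dots,c_{J_{m'}})$; it determines $(n,J)$. Let $W$ be the union of the $T$-orbits of these tuples, and let $K_w$ be the complement of the images of the charts in $w$. This is a system of supports with $k=4^L$ arcs. Note that $k$ does not depend on $m'$ or $L'$.

Define an isometry $U\colon L^2(M)\to\ell^2(W)\otimes L^2(M)$ by
\[
(Uy)_{w(n,J)}=(L^mL'^{m'})^{-1/2}\,\Phi(J)^{1/2}y,
\]
with all other entries zero. Put $\xi=U1$. Then $\xi a_i=Ua_i$.

Call $(n,J)$ \emph{good} if the $n_j$ lie in $[L+\ell,2L-\ell)$, the levels of the $J_j$ lie in $[L'+\ell,2L'-\ell)$, and every cylinder of level $\ell$ containing some $\omega_j$ contains one of $\omega_1,\dots,\omega_m$. The entries of $\xi$ at the other pairs have total squared norm at most $3\delta$.

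For a good pair, every $I_j$ of the third kind has a parent of level at least $\ell$. So each $g\in\Sigma$ is affine on these parents and on all the $I_j$ and $J_j$. It follows that $gw(n,J)=w(n',gJ)$, where $n'_j$ is the level of $gI_j$. By equivariance of $\Phi$, the unit vectors $\Delta(u_g)\xi$ and $Uu_g$ agree at all these indices. They therefore differ by at most $2\sqrt{3\delta}$, and so $\|\Delta(b_i)\xi-\xi a_i\|_2\le\varepsilon_0$ for all $i$.

Proposition \ref{key} now gives an invariant point $\Xi_{L'}$. For locally constant $\phi$ and large $L'$, put
\[
\Phi'_{L'}(\phi\otimes\psi)=L'^{-m'}\sum_J\phi(J)\,\Phi(J)^{1/2}\,\Xi_{L'}(\psi)\,\Phi(J)^{1/2},
\]
where $\phi(J)$ is the value of $\phi$ on $J$. These maps are unital and positive, commute with right multiplication by $N$, and send $\phi\otimes1$ to $\Phi(\phi)$. For fixed $g\in T$, only the $J$ having a level within bounded distance of $L'$ or $2L'$ spoil equivariance, and they contribute $O(1/L')$ in norm. So a weak$^\ast$ cluster point $\Phi'$, as $L'\to\infty$, is an extension of $\Phi$.

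The set $K_{w(n,J)}$ is a union of cylinders of level $2L$ that contain none of $\omega_1,\dots,\omega_{m'}$. Hence
\[
\nu_{2L}(\Phi')-\nu_{2L}(\Phi_{m'})\ge\liminf_{L'}\sum_w\langle\Xi_{L'}(K_w)\xi_w,\xi_w\rangle\ge\frac1{3(k+1)} .
\]
This holds for every $m'\ge m$, contradicting \eqref{greedy}.

The last assertion follows because a diffuse corner of $N'\cap\LL T$ would contain a Haar unitary, whose powers are weakly null.
\end{proof}

\begin{corollary}
A subfactor of $\LL T$ that contains a full subfactor is full and prime. Thus every subfactor of $\LL T$ is either full and prime, or has only subfactors with property $\Gamma$.
\end{corollary}

\begin{proof}
Let $N\subseteq N_1\subseteq\LL T$ with $N$ full. If $N_1$ had property $\Gamma$, it would have a weakly null central sequence of unitaries, contradicting Theorem \ref{main}. If $N_1$ were a tensor product of two II$_1$ factors, then each of them would be full and would have diffuse relative commutant, which is again impossible.
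\end{proof}

\begin{corollary}
No amplification of $\LL V$ embeds into $\LL T$, and no amplification of $\LL T$ embeds into $\LL F$.
\end{corollary}

\begin{proof}
The factors $\LL T$ and $\LL V$ are full \cite{HO}, and so are their amplifications. Since $V\times V\subseteq V$, every amplification $(\LL V)^s$ contains $\LL V\mathbin{\bar\otimes}(\LL V)^s$, which cannot embed into $\LL T$ by Theorem \ref{main}. Since $F\times F\subseteq T$, a full subfactor of $\LL F$ would give a full subfactor of $\LL T$ that commutes with a copy of $\LL F$.
\end{proof}

\section{A finitely presented simple group that is not $C^\ast$-simple}\label{s:fp}

In this section we prove the second result. As in \cite{LB}, the groups act on trees with amenable stabilizers. The new point is to take a contracting branch group, of the kind introduced by P. M. Neumann \cite{Neu}, as the group supported on a half-tree. Contraction then makes all but finitely many relations redundant, as it does in \cite{Gri,Nek}.

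Fix $d\ge5$. Put $X=\{1,\dots,d\}$, $Y=X\cup\{0\}$ and $A=\Alt(X)\subseteq\Alt(Y)$. Let $A$ act on the rooted tree $X^\ast$ by permuting the first letter. For $a\in A$, define an automorphism of $X^\ast$ by the recursion
\begin{equation}\label{rec}
b(a)=(b(a),a,1,\dots,1).
\end{equation}
These automorphisms form a group $B\cong A$. Put $K=\langle A,B\rangle$. This is a perfect group generated by a bounded automaton, so the following theorem applies to it.

\begin{theorem}[Bartholdi--Kaimanovich--Nekrashevych \cite{BKN}]
Every group generated by a bounded automaton is amenable.
\end{theorem}

The recursion embeds $K$ into $K^X\rtimes A$, and this embedding is onto. Indeed, if $s\in A$ fixes $2$ and sends $1$ to $3$, then $[b(a),sb(a')s^{-1}]=(1,[a,a'],1,\dots,1)$. Since $A$ is perfect, the image contains $A$ in the second coordinate. It therefore contains $B$ in the first coordinate, and hence $K$ in every coordinate.

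For $\{i,j\}=\{1,2\}$, let $L_i=K^Y\rtimes S_i$, where $S_i$ is a copy of $\Alt(Y)$. The stabilizer of $0$ in $L_i$ is the direct product of the $0$th coordinate, which we call $K_j$, and the subgroup $K^X\rtimes A\cong K$, which we call $K_i$. Define
\[
G=L_1\ast_{K_1\times K_2}L_2 .
\]
We write $A_i$ and $B_i$ for the copies of $A$ and $B$ in $K_i$. Thus $A_i$ is the stabilizer of $0$ in $S_i$.

\begin{theorem}\label{fp}
The group $G$ is finitely presented, simple and non-amenable. Its reduced $C^\ast$-algebra has a unique tracial state and is not simple.
\end{theorem}

\begin{proof}
We begin with finite presentability. For $y\in Y$, choose $s_{i,y}\in S_i$ sending $0$ to $y$. Let $\tilde G$ be the quotient of $S_1\ast S_2\ast B_1\ast B_2$ by the following finitely many relations, where $\{i,j\}=\{1,2\}$:
\begin{enumerate}
\item $A_1\cup B_1$ commutes with $A_2\cup B_2$;
\item $A_j\cup B_j$ commutes with $s(A_j\cup B_j)s^{-1}$, for $s\in S_i\setminus A_i$;
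\item $b_i(a)=\big(s_{i,1}b_j(a)s_{i,1}^{-1}\big)\big(s_{i,2}a_js_{i,2}^{-1}\big)$, for $a\in A$.
\end{enumerate}
Here $a_j$ and $b_j(a)$ denote the copies of $a$ and $b(a)$ in $A_j$ and $B_j$. These relations hold in $G$.

Put $\Lambda=A\ast B$, and let $\theta_i\colon\Lambda\to\tilde G$ be the homomorphism onto $\langle A_i,B_i\rangle$. By (1) and (2), there is a homomorphism $\pi_i\colon\Lambda^Y\rtimes S_i\to\tilde G$ that is the natural map on $S_i$ and equals $\theta_j$ on the $0$th coordinate. The recursion \eqref{rec} defines a homomorphism $\psi\colon\Lambda\to\Lambda^X\rtimes A$, and (3) says that $\theta_i=\pi_i\circ\psi$.

We claim that $\theta_1$ and $\theta_2$ kill every $w\in\Lambda$ that is trivial in $K$. We use induction on the syllable length $|w|$. If $|w|\le1$, then $w=1$. Otherwise $\psi(w)=(w_1,\dots,w_d)$, where each $w_x$ is trivial in $K$. Each $B$-syllable of $w$ contributes at most one syllable to $w_x$, and the $A$-syllables contribute none. So $|w_x|\le(|w|+1)/2<|w|$. By induction $\theta_j(w_x)=1$ for all $x$, and hence $\theta_i(w)=\pi_i(\psi(w))=1$.

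It follows that the $\pi_i$ descend to homomorphisms $L_i\to\tilde G$ that agree on $K_1\times K_2$. They define an inverse to the natural map $\tilde G\to G$. So $G$ is finitely presented.

Next, consider the Bass--Serre tree, which is $(d+1)$-regular. Let $e$ be its base edge, and let $H_i$ be the half-tree cut off by $e$ that contains the vertex fixed by $L_i$. The edges of $H_i$ are of the form $s_1s_2\cdots s_ne$, where $s_1\in S_i\setminus A_i$, $s_2\in S_j\setminus A_j$, and so on alternately. Since $s^{-1}K_js\subseteq K_i$ for $s\in S_i\setminus A_i$, the group $K_j$ fixes $H_i$ pointwise.

If an element of $K_i$ fixes $H_i$ pointwise, then its permutation in $A$ is trivial and each of its coordinates, viewed in $K_j$, fixes $H_j$ pointwise. By induction on the level, the element is trivial. So $G$ acts faithfully. Moreover, every half-tree $H$ is the support of a conjugate $K_H$ of $K_1$ or $K_2$.

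Let $G_0$ be a non-trivial normal subgroup, and let $1\ne g\in G_0$. There is a half-tree $H$ with $gH\cap H=\emptyset$. For $x,y\in K_H$ we then have $[x,y]=[[x,g],y]\in G_0$. As $K$ is perfect, $K_H\subseteq G_0$. Each of $K_1$ and $K_2$ contains a conjugate of the other, so $G_0$ contains both. Since $S_i$ is simple and meets $K_i$ non-trivially, $G_0=G$. Thus $G$ is simple.

The amalgamated subgroup has index $d+1>2$ in both factors, so $G$ contains a non-abelian free group. The amenable radical of $G$ is therefore trivial, and $C^\ast_r(G)$ has a unique tracial state by \cite{BKKO}.

Finally, we use the argument of \cite{HO}. The vertex stabilizers are amenable. The stabilizer of an end is an extension of an increasing union of subgroups of vertex stabilizers by a cyclic group, so it is amenable too. Hence the permutation representation $\pi$ of $G$ on an orbit of ends extends to $C^\ast_r(G)$. Choose non-trivial elements $x\in K_1$ and $y\in K_2$. They commute, and every end is fixed by one of them. So $(1-x)(1-y)$ is a non-zero element of $\mathbb C[G]$ in the kernel of $\pi$, and $C^\ast_r(G)$ is not simple.
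\end{proof}

\begin{corollary}
No algorithm decides, given a finite presentation of a group with trivial amenable radical, whether the group is $C^\ast$-simple.
\end{corollary}

\begin{proof}
If $H$ is a non-trivial finitely presented group, then $G\ast H$ is $C^\ast$-simple \cite{PS}. If $H$ is trivial, then $G\ast H=G$ is not. In both cases the amenable radical is trivial. By the Adian--Rabin theorem, triviality of $H$ is undecidable.
\end{proof}

\end{document}
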